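# Universal depth-one gates on almost-good quantum LDPC codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A family of LDPC stabilizer codes with constant rate and distance $\Omega(N/\log^7 N)$ is constructed on which single layers of disjoint gates, each on at most four qubits, generate a universal gate set on all logical qubits. Every layer preserves the code, so the only operators measured during a computation are the checks of one fixed code. The construction rests on a unitary form of code surgery. Logical qubits can be exchanged between any two LDPC codes of length at most $n$ by a circuit of depth $O(\log n)$ on $O(n\log n)$ qubits, in which every intermediate code is LDPC and keeps the smaller of the two distances up to a constant factor.

## 1 Introduction

Quantum low-density parity-check (LDPC) codes protect information with checks of bounded weight. If their distance grows polynomially, they have an error threshold even when syndrome measurements are faulty [1,2]. They can have constant rate and linear distance [3], and recent constructions combine nearly optimal or optimal parameters with a transversal non-Clifford gate [4,5]. One would like a universal set of gates on such a code to be equally simple.

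The Eastin–Knill theorem forbids a universal set that is transversal for one fixed partition of the qubits [6]. Jochym-O'Connor proposed a unitary way around it that retains sparse checks [7]. One forms the homological product of two codes with complementary transversal gates, unencodes one factor, applies a gate of the other, and re-encodes. This takes $n_1n_2$ qubits and polynomial depth, and it guarantees the distance of only one factor. Its threshold argument also assumes that the checks stay sparse during unencoding, which is not guaranteed in general.

Later work has lowered the cost of universality mainly through measurements. Examples are switching between product codes [8–11] and code surgery [12–14], which now extends to the measurement of Clifford operators [15]. Generic stabilizer codes can be rewired into one another [16], even without loss of distance [17], but the intermediate checks may be heavy. The adapter of Ref. [18] gives any LDPC code a unitary CNOT, after merging it with a toric code of $\Theta(d^2)$ qubits.

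A different route is to vary the partition from one gate to the next, a possibility already noted in Ref. [6]. Constant-depth circuits are universal on certain non-stabilizer codes, including hyperbolic ones with constant rate and logarithmic distance [19]. Dua, Holmes, Gullans and Albert recently found a finite catalogue of stabilizer codes whose depth-one gates are universal, and raised the problem of finding high-rate LDPC codes of this kind [20]. Ref. [21] obtains universal gates with bounded error spreading by shifting logical qubits around a cycle of slots, one qubit per slot. We know of no earlier family that combines universal constant-depth gates with sparse checks, constant rate and polynomial distance.

This work has two results.

1. **Any LDPC code** can be given a universal set of unitary gates with the help of a second LDPC code that has a transversal CCZ circuit (Corollary 6). If both have length at most $n$ and distance at least $d$, each gate uses $O(n\log n)$ qubits and depth $O(\log n)$. After every layer the state lies in an LDPC stabilizer code of distance $\Omega(d)$. This removes the product overhead, the polynomial depth and the sparsity assumption of Ref. [7].

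2. There are **LDPC stabilizer codes with parameters $[[N,\Theta(N),\Omega(N/\log^7N)]]$ whose depth-one gates are universal** (Theorem 10). Products of these gates implement $H$, $S$, CNOT and CCZ exactly on arbitrary logical qubits. No logical qubits are set aside as gauge qubits.

Several tools are borrowed. The graph of ancillas attached to a logical operator comes from Refs. [12,13], and Ref. [14] showed that $O(w\log w)$ ancillas suffice for an operator of weight $w$. We replace one stabilizer by an anticommuting one as in Refs. [16,17], in the order used for the lattice-surgery CNOT [22]. Moving logical qubits through a cycle of registers is the mechanism of Ref. [21], and our non-Clifford gate is that of Ref. [4]. The main new step is to grow and exchange the ancilla graphs unitarily, in logarithmic depth, through sparse codes of large distance. Such a deformation is short enough that all its stages can be stored at polylogarithmic cost. Symmetry then lets a few deformations reach every logical qubit.

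Section 2 develops the deformations. Section 3 turns them into logical gates, first of logarithmic depth and then of depth one, and discusses error correction. Section 4 gives the code family, and Section 5 lists open problems.

## 2 Sparse code deformations

### 2.1 Paths of codes

A *code* is the nonzero common $+1$ eigenspace of a list of commuting Hermitian Pauli operators, its *checks*, which may be redundant. A Pauli operator is *logical* if it preserves the code, or equivalently if it commutes with the checks. The distance is the least weight of a logical Pauli operator that does not act as a scalar.

A code is *sparse* if every check has weight $O(1)$ and every qubit lies in $O(1)$ checks. Implied constants depend only on the sparsity of the codes we start from. Idle qubits are held in $|0\rangle$ by weight-one checks and omitted from the notation. Logical gates are compared up to a global phase.

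A *layer of width $b$* is a tensor product of unitaries on disjoint sets of at most $b$ qubits, with no geometric constraint. A *path* of length $T$ is a sequence of codes on the same qubits,
$$\mathcal Q_0,\dots,\mathcal Q_T,\qquad \mathcal Q_t=L_t\mathcal Q_{t-1},$$
where each $L_t$ is a Clifford layer of width two. It is *$d$-protected* if every $\mathcal Q_t$ is sparse and has distance $\Omega(d)$. It is *closed* if $\mathcal Q_T=\mathcal Q_0$, and then $L_T\cdots L_1$ is a logical gate.

A Clifford layer of width two changes sparsity and distance by at most a factor of two. To show that a path is protected, it therefore suffices to examine codes spaced $O(1)$ layers apart.

### 2.2 Making a logical operator local

Let $\mathcal C$ be a sparse code. Let $P=\prod_{v\in W}P_v$ be a Hermitian logical Pauli operator with support $W$, where $P_v\in\pm\{X_v,Y_v,Z_v\}$. Fix a *root* $q\in W$ and a number $w\ge\max(|W|,2)$. Graphs may have parallel edges, and $\delta B$ denotes the set of edges with exactly one end in $B$.

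We first build a bounded-degree graph $F_0$. Each check $M$ anticommutes with an even number of the $P_v$. Pair up those vertices, and call the resulting set of edges $e(M)$. The graph $F_0$ consists of all these edges and a bounded-degree expander on $W$. We add isolated vertices to bring the vertex count to $2^m$, with $1\le m\le\lceil\log_2w\rceil$. After repeating each expander edge $O(1)$ times, we have
$$|\delta B|\ \ge\ \min\big(|B\cap W|,\ |W\setminus B|\big)\tag{1}$$
for every vertex set $B$ of every graph containing $F_0$.

Let $\Gamma\supseteq F_0$ be a connected graph with $\nu$ vertices, and place a new qubit on each edge. Set $P_v=1$ for $v\notin W$, and write
$$P(B)=\prod_{v\in B}P_v,\qquad G_v=P_v\,X(\delta\{v\}).$$
For any state $\psi$ of the original qubits, define
$$J_\Gamma\,\psi=2^{-(\nu-1)/2}\sum_{B\not\ni q}P(B)\psi\otimes|\delta B\rangle .\tag{2}$$
Among the original qubits, this map touches only $W\setminus\{q\}$.

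**Lemma 1.** *The map $J_\Gamma$ is an isometry. Its image is the space fixed by $Z(c)$ for every cycle $c$ of $\Gamma$ and by $G_v$ for every $v\ne q$. For each check $M$,*
$$M\,Z(e(M))\,J_\Gamma=J_\Gamma M,\qquad G_qJ_\Gamma=J_\Gamma P.\tag{3}$$

*Proof.* Since $\Gamma$ is connected, $B\mapsto\delta B$ is a bijection from the vertex sets avoiding $q$ to the edge sets that meet every cycle evenly. Hence $J_\Gamma$ is an isometry, and the states fixed by all $Z(c)$ are those of the form $\sum_{B\not\ni q}\psi_B\otimes|\delta B\rangle$. For $v\ne q$, such a state is fixed by $G_v$ exactly when $\psi_{B\triangle\{v\}}=P_v\psi_B$ for all $B$. This holds for every $v\neq q$ exactly when $\psi_B=P(B)\psi_\emptyset$.

The parity of $|e(M)\cap\delta B|$ is that of the number of $v\in B$ for which $P_v$ anticommutes with $M$. The sign from $Z(e(M))$ thus cancels the sign from moving $M$ past $P(B)$, which gives the first identity. The product of all the $G_v$ is $P$, and $P$ commutes with every $P(B)$. This gives the second. ∎

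If $q$ has bounded degree, Eq. (3) turns $P$ into an operator of bounded weight. We want to reach such a graph quickly, without creating any other heavy check on the way. The following lemma is proved in the Appendix.

**Lemma 2.** *Let $F_0$ be a bounded-degree graph on $2^m$ vertices, and let $\lambda=5m-2$. There are bounded-degree graphs $F_1,\dots,F_\lambda$, each with at most $2^m$ vertices, such that $F_\lambda$ is a single vertex without edges. For each $i<\lambda$ there is a map $\varphi$ from the vertices of $F_i$ to those of $F_{i+1}$ that is at most two-to-one and sends the ends of every edge to vertices at distance at most three.*

**Lemma 3.** *There are connected graphs $\Gamma_0,\dots,\Gamma_{2\lambda}$ containing $F_0$, using $O(w\log w)$ edges in all, with the following properties.*

1. *Every vertex other than $q$ has bounded degree. In $\Gamma_{2\lambda}$, so does $q$.*
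2. *The cycle space of each $\Gamma_j$ is spanned by a set of cycles of bounded length, with each edge in $O(1)$ of them.*
3. *The map $J_{\Gamma_0}$ is implemented by $O(1)$ Clifford layers of width two, and $O(1)$ more turn $J_{\Gamma_j}$ into $J_{\Gamma_{j+1}}$. These layers touch only $W\setminus\{q\}$ and the edge qubits.*

*Proof.* Put $q_0=q$ and $q_{i+1}=\varphi(q_i)$. The *tower* $K_j$ is the disjoint union of $F_0,\dots,F_j$, together with an edge, called a *rung*, from $v$ to $\varphi(v)$ for each vertex $v$ of $F_0,\dots,F_{j-1}$. It has bounded degree. A *spoke* is an additional edge from $q$ to another vertex. We regard $q$ itself as always having an empty spoke. Define the graphs as follows.

- For $0\le j\le\lambda$, the graph $\Gamma_j$ is $K_j$ with spokes to all vertices of $F_j$ and to $q_1,\dots,q_{j-1}$.
- For $1\le i\le\lambda$, the graph $\Gamma_{\lambda+i}$ is $K_\lambda$ with spokes to $q_1,\dots,q_{\lambda-i}$.

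These graphs are connected, and $\Gamma_{2\lambda}=K_\lambda$. This proves property 1 and the size bound.

For property 2 we use two kinds of cycles. For each edge $uv$ of a level $F_i$ below the top, take $uv$, the rungs from $u$ and $v$, and a path of length at most three from $\varphi(u)$ to $\varphi(v)$ in $F_{i+1}$. For each tower edge whose ends both have spokes, take that edge and those spokes.

Each of these cycles has bounded length and is indexed by a tower edge that it contains. The tower has bounded degree, so each tower edge lies in $O(1)$ of them. The spoke of $v$ lies only in cycles indexed by edges at $v$.

Now take any element of the cycle space. Adding cycles of the first kind, from the bottom level upward, removes its edges in all levels but the top. Adding cycles of the second kind then removes the top edges and the rungs between vertices with spokes. The other rungs form a forest in which each component contains exactly one vertex with a spoke. Together with the spokes they form a tree, so what remains of our element is empty. This proves property 2.

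For property 3, let $b_v$ indicate whether $v\in B$, so that $b_q=0$. In Eq. (2), the edge $uv$ holds $b_u+b_v$ and the spoke of $v$ holds $b_v$. All additions below are performed by CNOT gates.

- To implement $J_{\Gamma_0}$, put the spokes in $|+\rangle$ and apply $P_v$ controlled on the spoke of $v$. Then add to each edge of $F_0$ the spokes of its ends.
- To pass from $\Gamma_j$ to $\Gamma_{j+1}$ with $j<\lambda$, put the spokes of $F_{j+1}$ in $|+\rangle$. Add to each new tower edge the spokes of its ends. Then clear the spoke of each $v\neq q_j$ in $F_j$ by adding to it the rung from $v$ and the spoke of $\varphi(v)$.
- In each later step, clear the last spoke, that of some $q_i$, by adding to it the rung $q_{i-1}q_i$ and the spoke of $q_{i-1}$.

Each batch consists of commuting gates, $O(1)$ per qubit, and so fits into $O(1)$ layers. ∎

For each pair $(P,q)$ we fix one such construction, with its own edge qubits, and write $J_P=J_{\Gamma_{2\lambda}}$.

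### 2.3 Replacing one fixed logical operator by another

Write $\mathcal C_g$ for the subspace of $\mathcal C$ on which a logical operator $g$ equals $+1$.

**Lemma 4.** *Let $\mathcal C$ be a sparse code of distance at least $d$. Let $g$ and $h$ be anticommuting Hermitian logical Pauli operators of weight at most $w$, whose supports meet in a single qubit $q$, taken as the root of both. There is a $d$-protected path from $J_g\mathcal C_g$ to $J_h\mathcal C_h$ that acts as*
$$J_g\psi\ \longmapsto\ J_h\,\frac{g+h}{\sqrt2}\,\psi .$$
*It has length $O(\log w)$ and uses $O(w\log w)$ qubits beyond those of $\mathcal C$.*

*Proof.* We use primes for the objects attached to $h$. The maps $J_{\Gamma_i}$ and $J_{\Gamma'_j}$ touch disjoint sets of qubits, so they commute. Moreover, $g$ commutes with $J_{\Gamma'_j}$ and $h$ commutes with $J_{\Gamma_i}$. The path has three parts.

First, grow the graph of $h$ by Lemma 3, which produces $J_gJ_h\psi$. Now $G_q$ and $G'_q$ anticommute and both have bounded weight. Second, apply the Clifford gate $(G_q+G'_q)/\sqrt2$, which takes $O(1)$ layers. By Eq. (3), it replaces $\psi$ by $(g+h)\psi/\sqrt2$, and this maps $\mathcal C_g$ onto $\mathcal C_h$. Third, remove the graph of $g$ by running Lemma 3 backwards.

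By symmetry between $g$ and $h$, it remains to examine the codes $\mathcal Q=J_gJ_{\Gamma'_j}\mathcal C_g$. The same argument, without the primed terms, covers $J_g\mathcal C_g$.

*Sparsity.* By Lemma 1, the code $\mathcal Q$ is defined by the following checks:

- $M\,Z(e(M))\,Z(e'(M))$ for each check $M$ of $\mathcal C$;
- $Z(c)$ for the spanning cycles of both graphs;
- $G_v$ for all $v$, including $q$;
- $G'_v$ for $v\ne q$.

The one operator that could be heavy, $G'_q$, is not on the list. Lemma 3 shows that the list is sparse.

*Distance.* Let $E$ be a logical Pauli operator of $\mathcal Q$ that does not act as a scalar, and let $E_0$ be its factor on the original qubits. It commutes with all cycle checks. Hence the edges on which it acts by $X$ or $Y$ form cuts $\delta B$ and $\delta B'$ of the two graphs, with $q\notin B,B'$. Multiply $E$ by the checks $G_v$ for $v\in B$ and $G'_v$ for $v\in B'$. The result is diagonal on the edges. On the original qubits it acts, up to a phase, as
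$$\tilde E=E_0\,g(B)\,h(B').$$
Comparing the components in which every edge holds zero shows that $E$ acts on $\mathcal Q$ as $\tilde E$ acts on $\mathcal C_g$. Thus $\tilde E$ commutes with $g$ and with the checks of $\mathcal C$, and it is not a scalar on $\mathcal C_g$.

For $\alpha,\beta\in\{0,1\}$, the logical operator $\tilde Eg^\alpha h^\beta$ is not a scalar on $\mathcal C$. Indeed, it anticommutes with $g$ if $\beta=1$, and it agrees with $\tilde E$ on $\mathcal C_g$ if $\beta=0$. So it has weight at least $d$. By Eq. (1), we can choose $\alpha$ and $\beta$ so that $g(B)g^\alpha$ and $h(B')h^\beta$ have weights at most $|\delta B|$ and $|\delta B'|$. Therefore
$$d\le\operatorname{wt}(E_0)+|\delta B|+|\delta B'|\le\operatorname{wt}(E).\qquad∎$$

## 3 Fault-tolerant logical gates

### 3.1 Gates of logarithmic depth on any code

Every code $\mathcal A$ with a logical qubit has anticommuting Hermitian logical Pauli operators $X_a,Z_a$ whose supports meet in one qubit. To see this, let $X_a$ be nontrivial of minimum weight, and pick $q$ in its support. The rest of the support is smaller than the distance, so the cleaning lemma [23] moves an anticommuting logical operator off it. For a CSS code, take the first operator of pure type and keep only the opposite-type part of the second. After renaming if necessary, $X_a$ is then of $X$ type and $Z_a$ of $Z$ type.

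We call $\hat{\mathcal A}=J_{X_a}\mathcal A_{X_a}$ the *spare block*. It is prepared once and reused. For commuting Hermitian Pauli operators $U$ and $V$, put
$$\Lambda(U,V)=\frac{1+U}{2}+\frac{1-U}{2}\,V .$$
For example, $\Lambda(\bar Z_i,\bar X_j)$ is a logical CNOT.

**Theorem 5.** *Let $\mathcal A$ and $\mathcal D$ be sparse codes of distance at least $d$. Let $U$ and $V$ be Hermitian logical Pauli operators of $\mathcal D$ with disjoint supports. Let $w\ge2$ bound the weights of $U$, $V$, $X_a$ and $Z_a$. Then a closed $d$-protected path at $\hat{\mathcal A}\otimes\mathcal D$ implements $1\otimes\Lambda(U,V)$. It has length $O(\log w)$ and uses $O(w\log w)$ qubits beyond those of $\mathcal A\otimes\mathcal D$.*

*Proof.* Apply Lemma 4 to $\mathcal A\otimes\mathcal D$ four times, along the sequence
$$X_a\ \to\ Z_aU\ \to\ X_aV\ \to\ Z_a\ \to\ X_a .$$
Consecutive operators anticommute, and their supports meet only in $q$. The resulting path is closed.

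On a joint eigenspace $U=u$, $V=v$, the four unitaries act only on the logical qubit $a$, which starts in $|+\rangle$.

- The first, $(X+uZ)/\sqrt2$, gives $|0\rangle$ if $u=1$ and $|1\rangle$ if $u=-1$.
- The second, $(uZ+vX)/\sqrt2$, gives $\epsilon(|0\rangle+v|1\rangle)/\sqrt2$. Here $\epsilon=1$ if $u=1$, and $\epsilon=v$ if $u=-1$.
- The third, $(vX+Z)/\sqrt2$, gives $\epsilon|0\rangle$.
- The fourth, $(Z+X)/\sqrt2$, gives $\epsilon|+\rangle$.

The factor $\epsilon$ is the eigenvalue of $\Lambda(U,V)$. ∎

Supports are automatically disjoint when $U$ and $V$ lie in different blocks. Three CNOTs therefore exchange logical qubits between any two sparse codes. If $\mathcal A$ is a good LDPC code [3] of length $O(d)$, then the entire ancilla system has $O(w\log w)$ qubits whenever $w\ge d$.

Logarithmic depth is necessary for such an exchange in general. Consider the 2D and 3D toric codes of side $d$. The circuit must map a string operator of weight $d$ to an operator that meets $d^2$ disjoint strings. With layers of width two, this takes depth at least $\log_2d$.

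Two identities lead to universality. First, if $\bar X,\bar Y,\bar Z$ belong to a logical qubit in a block other than that of $U$, then
$$\Lambda(U,\bar X)\,\Lambda(U,\bar Y)\,\Lambda(U,\bar Z)=\frac{1+U}{2}+i\,\frac{1-U}{2}=e^{i\pi/4}e^{-i\pi U/4}.\tag{4}$$

For the second, call a layer $\Theta$ of CCZ gates a *cubic layer* of a CSS code if it preserves the code and acts on logical basis states as $|x\rangle\mapsto(-1)^{f(x)}|x\rangle$, where $f$ is a multilinear polynomial of degree exactly three over $\mathbb F_2$. The degree does not depend on the choice of CSS logical basis. Let $x_{j_1}x_{j_2}x_{j_3}$ be a monomial of $f$, and let $\mathbf e_j$ denote a unit vector. For any bits $u_1,u_2,u_3$,
$$\prod_{I\subseteq\{1,2,3\}}(-1)^{f\left(x+\sum_{i\in I}u_i\mathbf e_{j_i}\right)}=(-1)^{u_1u_2u_3}.\tag{5}$$
If some $u_i=0$, the factors cancel in pairs. Otherwise the exponent is a third finite difference of $f$, which equals the coefficient of the chosen monomial.

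Now let the $u_i$ be logical qubits outside the block. Each factor in Eq. (5) is $\Theta$ conjugated by CNOTs from $u_i$ to $x_{j_i}$, for $i\in I$. Eight uses of $\Theta$ thus give one CCZ on the $u_i$ and leave the block unchanged, whatever its logical state.

**Corollary 6.** *Let $\mathcal C$ be any sparse code, and let $\mathcal C'$ be a sparse CSS code with a cubic layer. Suppose both have length at most $n$ and distance at least $d$. Each of $H$, $S$, CNOT and CCZ, on any logical qubits of $\mathcal C$, is implemented exactly by a unitary circuit of depth $O(\log n)$ on $O(n\log n)$ qubits. The auxiliary blocks are returned unchanged. After every layer, the state lies in a sparse stabilizer code of distance $\Omega(d)$.*

*Proof.* Use Theorem 5 with $\mathcal D=\mathcal C\otimes\mathcal C'$ and with $\mathcal A$ a copy of $\mathcal C$. Eq. (4) gives $e^{-i\pi U/4}$ for every Hermitian logical Pauli operator $U$ of $\mathcal C$. Every one- or two-qubit Clifford gate is a product of $O(1)$ such rotations. Eq. (5) gives CCZ. ∎

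### 3.2 Gates of depth one

We now build one fixed code that contains every stage of several closed paths. Each path costs space, so we cannot afford one for each logical qubit. Symmetry reduces the number needed.

An *automorphism* of a code is a permutation of its qubits that preserves it. We say that a code has *$r$ seeds* if there are $r$ Hermitian logical Pauli operators whose images under automorphisms generate the logical Pauli group up to phases. Every code with $k$ logical qubits has $2k$ seeds.

**Theorem 7.** *Let $\mathcal C$ be a sparse $[[n,k,d]]$ CSS code with a cubic layer and $r$ seeds. There is a sparse $[[N,K,D]]$ stabilizer code with*
$$n\le N=O(rn\log^2n),\qquad \frac KN\ge\frac{k}{2n},\qquad D=\Omega(d),$$
*on which each of $H$, $S$, CNOT and CCZ, on any logical qubits, is a product of $O(k\log n)$ code-preserving layers of width four. In particular, these layers generate a dense subgroup of $\mathrm{PU}(2^K)$.*

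*Proof.* Choose a CSS logical basis of $\mathcal C$ with $\bar X_1=X_a$ and $\bar Z_1=Z_a$ as in Section 3.1. The cubic layer implies $k\ge3$.

**Step 1: the home code.** Let
$$\mathcal H=\mathcal C\otimes\mathcal C\otimes\mathcal C\otimes\hat{\mathcal C},$$
with enough idle qubits for the paths below. It has $O(n\log n)$ qubits. We call its factors blocks 1, 2, 3 and the spare block. The spare block carries logical qubits $2,\dots,k$. Logical qubit 1 of block 1 is the *hub*. We use the following Clifford gates of $\mathcal H$.

(a) The gates $\Lambda(U,V)$ with $U\in\{\bar X_1,\bar Z_1\}$ on block 1 and $V\in\{\bar X_1,\bar Y_1,\bar Z_1\}$ on block 2.

(b) The gates $\Lambda(U,V)$ with $U=\bar Z_1$ on block 1 and $V$ a seed on block 2.

(c) The qubitwise swap of blocks 1 and 2. Also, for each automorphism $\pi$, the layer that swaps qubit $v$ of block 2 with qubit $\pi(v)$ of block 3, for all $v$.

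(d) The qubitwise CNOT from block 2 onto the $n$ original qubits of the spare block.

(e) The path of Lemma 4 that takes the spare block from $J_{X_a}\mathcal C_{X_a}$ to $J_{Z_a}\mathcal C_{Z_a}$, followed by the qubitwise CNOT from its original qubits onto block 2, followed by the reversed path.

We check the last two. The map $J_{X_a}$ acts on the original qubits only through $X$ operators, so it commutes with the layer in (d). On $\mathcal C\otimes\mathcal C$ that layer applies a CNOT to each pair of logical qubits, and here the first target is in $|+\rangle$. Hence (d) preserves $\mathcal H$ and applies CNOTs from block 2 to the spare block on logical qubits $2,\dots,k$.

Similarly, the CNOT layer in (e) commutes with $J_{Z_a}$, and its first logical control is in $|0\rangle$. The path changes only that logical qubit. Hence (e) applies CNOTs from the spare block to block 2 on logical qubits $2,\dots,k$.

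The gates (c) and (d) are single layers. By Theorem 5 and Lemma 4, the gates (a), (b) and (e) come from $r+7$ closed $d$-protected paths of length $O(\log n)$.

**Step 2: these gates generate the Clifford group of $\mathcal H$.** A *word* is a product of the gates (a)–(e) and their inverses. By Eq. (4), the gates (a) give $S$ and $HSH$ on the hub, and hence all its single-qubit Clifford gates.

Say that a logical Pauli operator $P$ outside block 1 is *reached* if the gate that applies $P$ controlled on the hub is a word. Reached operators are closed under products and under multiplication by $i$. They are also closed under conjugation by words that act trivially on block 1.

The seeds on block 2 are reached by (b). Conjugation by the swaps of blocks 2 and 3 reaches their images under all automorphisms, on both blocks. Every logical Pauli operator on either block is, up to phase, a product of at most $2k$ such images. It is therefore reached by a word of length $O(k)$.

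For $j\ge2$, conjugating $\bar X_j$ of block 2 by (d) multiplies it by $\bar X_j$ of the spare block. Conjugating $\bar Z_j$ of block 2 by (e) multiplies it by $\bar Z_j$ of the spare block. These two operators of the spare block are thus reached as well.

Controlled-$\bar X_j$, controlled-$\bar Z_j$ and $H$ on the hub give CNOTs in both directions. So we can swap the hub with any logical qubit outside block 1, and hence swap any two such qubits. Conjugating a swap between qubits of blocks 2 and 3 by the swap of blocks 1 and 2 gives access to the rest of block 1. Every one- or two-qubit logical Clifford gate of $\mathcal H$ is therefore a word of length $O(k)$.

**Step 3: the code.** For each of the $r+7$ paths $\mathcal Q_0,\dots,\mathcal Q_T$, introduce separate registers, called *stations*, that hold the codes $\mathcal Q_1,\dots,\mathcal Q_{T-1}$. A single *home* register holding $\mathcal H$ serves as $\mathcal Q_0$ and $\mathcal Q_T$ for every path. These registers have $N_0=O(rn\log^2n)$ qubits in total. Add $\mu=\lceil N_0/n\rceil$ *memory* blocks, each holding $\mathcal C$.

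Our code is the tensor product of all these codes. It is sparse and has distance $\Omega(d)$, because each factor does. Its length is at most $2\mu n$, and it has at least $\mu k$ logical qubits. This proves the stated parameters.

For $1\le t\le T$, act on the registers of $\mathcal Q_{t-1}$ and $\mathcal Q_t$ by
$$E_t=\mathrm{SWAP}\cdot\big(L_t\otimes L_t^\dagger\big).\tag{6}$$
This unitary preserves $\mathcal Q_{t-1}\otimes\mathcal Q_t$. It is a layer of width four, since each gate of $L_t$, its inverse on the other register, and the corresponding qubit swaps together act on at most four qubits.

Identify the logical space of station $t$ with $\mathcal H$ through $L_t\cdots L_1$. For $t<T$, the layer $E_t$ then swaps the logical contents of its two registers. Any two of the home and station registers can thus be swapped in $O(\log n)$ layers.

If the path implements $R$, then $E_T$ swaps the contents of the last station and the home, and applies $R$ to the home and $R^{-1}$ to that station. Combining it with swaps, we can apply $R$ to the home and $R^{-1}$ to any chosen station in $O(\log n)$ layers.

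**Step 4: removing the action on the station.** The layers (c), (d) and $\Theta$ can be applied directly to the home. By Step 3, any word of length $O(k)$ can therefore be applied to the home in $O(k\log n)$ layers, at the price of some unitary on one chosen station.

Implement a word $R$ with its side effect on one station, and a word $R'$ with its side effect on a different one. The group commutator of these two circuits acts as $RR'R^{-1}R'^{-1}$ on the home and as the identity elsewhere.

The three-qubit Clifford group modulo phases is perfect. Indeed, its quotient by the Pauli group is the nonabelian simple group $\mathrm{Sp}(6,2)$, which acts irreducibly and nontrivially on $\mathbb F_2^6$. Since the group is finite, each element is a product of $O(1)$ commutators. By Step 2, every one- or two-qubit Clifford gate on the home is now available, without side effects, in $O(k\log n)$ layers. Eq. (5), with $\Theta$ on block 2, gives CCZ on three logical qubits of block 3.

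**Step 5: reaching all logical qubits.** The qubitwise swap of block 2 with a memory block is a code-preserving layer. Conjugating a logical swap between qubits of blocks 2 and 3 by this layer exchanges a memory qubit with a qubit of block 3. With Step 4, any memory qubit can then be swapped with any home qubit.

Conjugating such a swap by the exchange of the home with a station swaps a memory qubit with any qubit of that station. Hence any two logical qubits can be swapped in $O(k\log n)$ layers, and the gates of Step 4 can be applied anywhere. Finally, the Clifford group together with any non-Clifford gate generates a dense subgroup of the projective unitary group [24]. ∎

The layers above respect different partitions of the qubits, so the Eastin–Knill theorem does not apply to the group they generate.

### 3.3 Correcting errors

Suppose that $s$ qubits are in error before a layer of width four and that $s'$ of its gates fail. Afterwards, the error is supported on at most $4(s+s')$ qubits. With ideal recovery after each layer, the gates of Theorem 7 therefore tolerate $\lfloor(D-1)/8\rfloor$ arbitrary faults in every layer. Those of Corollary 6 tolerate $\Omega(d)$ faults per layer.

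Random errors also stay under control. An error is *local stochastic* with rate $p$ if its support contains any given set $B$ with probability at most $p^{|B|}$. Every set $B$ meets at least $|B|/4$ of the parts of a width-four layer. For $B$ to lie in the outgoing support, each of those parts must contain an incoming error. If $4p\le1$, a union bound shows that the outgoing rate is at most $(4p)^{1/4}$.

Local stochastic errors are the input handled by the threshold theorems for sparse codes, which repeat noisy syndrome measurements and then apply a minimum-weight correction [1,2]. We add nothing to those theorems. Ref. [7] invokes them under the assumption that all intermediate codes are sparse. In Corollary 6 that assumption is proved, and in Theorem 7 the code never changes.

## 4 Universal constructions

### 4.1 Few seeds from symmetry

The loss of relative distance in Theorem 7 is a factor $O(r\log^2n)$, so we need a code with few seeds.

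**Lemma 8.** *If a CSS code has a group of automorphisms of odd order with $b$ orbits on its qubits, then it has $2b$ seeds.*

*Proof.* As a representation of the group, $\mathbb F_2^n$ is generated by $b$ unit vectors, one from each orbit. The $X$-type logical operators modulo stabilizers form a quotient of a subrepresentation of $\mathbb F_2^n$. The group has odd order, so by Maschke's theorem that subrepresentation is a direct summand. The logical space is therefore a quotient of $\mathbb F_2^n$ itself, and is generated by $b$ elements. The same holds for the $Z$-type operators. ∎

### 4.2 Almost-good codes

We use the following result of Li, Li and Liu. It is Theorem 1.1 of Ref. [4] for three blocks, together with the construction that proves it. That construction uses the complexes of Dinur, Lin and Vidick [25] and is reviewed in Section 1 of Ref. [5].

**Theorem 9** ([4]). *There is an infinite family of sparse binary CSS codes with parameters $[[n,\Theta(n),\Omega(n/\log^2n)]]$, each a tensor product of three blocks, with the following properties.*

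1. *The code is preserved by a circuit of CCZ gates in which each qubit occurs $O(1)$ times. Its logical action is $(-1)^f$ for a nonzero trilinear form $f$ on the three blocks.*
2. *Each block is the code of a sheaf with stalks of bounded size on a bounded-degree cubical complex. The vertex set is $\mathbb Z_\ell\times\Sigma^3\times\{0,1\}^3$, where $\ell$ is odd and $|\Sigma|=O(\log n)$. The group $\mathbb Z_\ell$ acts on the complex by covering transformations, and the sheaves are pulled back from the quotient.*

**Theorem 10.** *There is an infinite family of LDPC stabilizer codes on qubits with parameters*
$$[[\,N,\ K=\Theta(N),\ D=\Omega(N/\log^7N)\,]]$$
*whose code-preserving layers of width four generate a dense subgroup of $\mathrm{PU}(2^K)$. Each of $H$, $S$, CNOT and CCZ, on any logical qubits, is exactly a product of $O(N\log N)$ such layers.*

*Proof.* Take a code from Theorem 9. Use the same stalk basis on all cells above a given cell of the quotient. This choice affects sparsity, distance and the CCZ circuit only by constant factors. The group $\mathbb Z_\ell$ now permutes the qubits freely and preserves the code. It has $n/\ell=O(\log^3n)$ orbits, so Lemma 8 gives $r=O(\log^3n)$ seeds.

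Let $\Delta=O(1)$ bound the number of CCZ gates on any qubit. Encode each qubit by $|x\rangle\mapsto|x\rangle^{\otimes\Delta}$, and let its different CCZ gates act on different copies. This standard step makes the circuit a single layer with the same logical action. A nonzero trilinear form has degree three, so this layer is cubic.

The new code is sparse and CSS, with length $\Delta n$ and the same number of logical qubits. Its distance has not decreased. The automorphisms lift to it, so it still has $r$ seeds.

Theorem 7 now gives a code of constant rate with $n\le N=O(n\log^5n)$ and
$$D=\Omega(n/\log^2n)=\Omega(N/\log^7N).$$
Each of the listed gates takes $O(n\log n)=O(N\log N)$ layers. ∎

Only two of the seven logarithms come from our construction. A good LDPC code with a cubic layer and $O(1)$ seeds would give $D=\Omega(N/\log^2N)$. Without using any symmetry, the good codes of Ref. [5] with $r=2k$ give constant rate and $D=\Omega(\sqrt N/\log N)$.

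## 5 Conclusion

We have shown that logical information can be moved between arbitrary LDPC codes by a unitary circuit of logarithmic depth and near-linear size, with sparse checks and the distance preserved up to a constant at every step. This gives universal unitary gates without forming a homological product. Storing the stages of a few such circuits yields a fixed LDPC code of constant rate and almost linear distance whose depth-one gates are universal.

Several problems remain. The distance is not linear, and it cannot become linear while logarithmically many stages are stored in separate blocks. The codes need long-range connections, are not CSS in general, and have constants that we made no effort to reduce. We have not given an efficient decoder for them. An individual logical gate in Theorem 10 may also take $O(N\log N)$ layers, compared with $O(\log n)$ when the code is allowed to change. It would be interesting to know whether a fixed LDPC code with these parameters can reach every elementary logical gate in polylogarithmically many layers, and whether layers of width two suffice.

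## Appendix: Contracting a bounded-degree graph

*Proof of Lemma 2.* Label the vertices of $F_0$ by $\{0,1\}^m$. Let $\mathrm{DB}_m$ be the de Bruijn graph, which joins $x_1\cdots x_m$ to $x_2\cdots x_mb$ for $b=0,1$. Its degree is at most four. We discard loops throughout.

Call a permutation of $\{0,1\}^m$ *short* if it moves each vertex by distance at most two in $\mathrm{DB}_m$. The rotation $\rho:x_1\cdots x_m\mapsto x_2\cdots x_mx_1$ and its inverse are short. So is any permutation that changes only the first bit, because $0x_2\cdots x_m$ and $1x_2\cdots x_m$ are both within distance one of $x_2\cdots x_m0$.

By Beneš's theorem [26], every permutation of $\{0,1\}^m$ is a product of $2m-1$ permutations that each change only one bit position, in the order $1,2,\dots,m,\dots,2,1$. A permutation changing only position $i$ has the form $\rho^{1-i}\gamma\rho^{i-1}$, where $\gamma$ changes only the first bit. Between consecutive factors, the powers of $\rho$ cancel to $\rho^{\pm1}$. Every permutation is thus a product $\sigma_1\cdots\sigma_{4m-3}$ of short ones.

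Split the edges of $F_0$ into $O(1)$ matchings. Regard each matching as an involution $\pi$, factor it as above, and put
$$\pi_j=\sigma_j\cdots\sigma_{4m-3}\qquad(1\le j\le4m-2),$$
so that $\pi_1=\pi$ and $\pi_{4m-2}$ is the identity. Let $F_j$ consist of $\mathrm{DB}_m$ and an edge from $x$ to $\pi_j(x)$, for every $x$ and every matching. These graphs have bounded degree.

Take $\varphi$ to be the identity in this range. The ends of an edge of $F_0$ are adjacent in $F_1$. Since $\pi_j(x)=\sigma_j(\pi_{j+1}(x))$, the vertices $x$ and $\pi_j(x)$ are within distance three in $F_{j+1}$.

We have now reached $F_{4m-2}=\mathrm{DB}_m$. For $1\le i\le m$, put $F_{4m-2+i}=\mathrm{DB}_{m-i}$ and let $\varphi$ delete the last bit. This map is two-to-one and sends adjacent vertices to adjacent or equal ones. The final graph $F_{5m-2}=\mathrm{DB}_0$ is a single vertex. ∎
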